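\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Problem}[Prop]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\rp}{\mathbb RP}
\newcommand{\eps}{\varepsilon}
\newenvironment{pf}{\par\noindent{\bf Proof. }}{\hfill$\blacksquare$\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\title[Absolute retracts and the double dimension]{Absolute retracts that do not embed in the double dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 2$ we construct a compact $n$-dimensional absolute retract that does not embed in $\R^{2n}$. This answers a problem of K.~Borsuk in the negative. The example is a polyhedron away from one point, and no neighborhood of that point embeds in $\R^{2n}$. The construction uses a degree two surgery resembling the one that Dydak and Levin used for maps to the projective plane. Repeated along the digits of an irrational $2$-adic number, the surgery forces certain local intersection numbers to vanish, and the Borsuk--Ulam Theorem forbids that.
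\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compactum (a compact metrizable space) is an {\it absolute retract}, or AR, if it is a retract of every metric space containing it. It is an {\it absolute neighborhood retract}, or ANR, if it is always a retract of some neighborhood. For a compactum $X$ of finite dimension both notions have an intrinsic description (see \cite[Chapter V]{Bo}):
\begin{itemize}
\item[a.] $X$ is an ANR if and only if it is locally contractible.
\item[b.] $X$ is an AR if and only if it is contractible and locally contractible.
\end{itemize}
We are concerned with the dimension of the Euclidean space needed to contain such an $X$. Two classical results frame the question. The first is due to Menger and N\"obeling, with sharpness shown by van Kampen \cite{vK} and Flores. The second comes from the embedding theory of van Kampen, Shapiro and Wu.

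\begin{Thm}\label{MN}
Every $n$-dimensional compactum embeds in $\R^{2n+1}$. The $n$-skeleton of the $(2n+2)$-simplex does not embed in $\R^{2n}$.
\end{Thm}

\begin{Thm}\label{Polyhedra}
If $n\ge 3$, then every compact contractible polyhedron of dimension $n$ embeds in $\R^{2n}$.
\end{Thm}

Some local hypothesis is needed in Theorem \ref{Polyhedra}: for each $n\ge1$ there is a contractible $n$-dimensional compactum that does not embed in $\R^{2n}$ (see \cite{RS}). In dimension one, local contractibility is enough, since $1$-dimensional ARs are dendrites and dendrites are planar. This leads to an old problem in the theory of retracts (see \cite{MS} and the introduction of \cite{Me}).

\begin{Problem}[Borsuk]\label{BorsukProblem}
Does every $n$-dimensional compact AR embed in $\R^{2n}$?
\end{Problem}

The strongest results on \ref{BorsukProblem} known to us are those of Melikhov and Shchepin \cite{MS}.

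\begin{Thm}\label{MSThm}
\hfill
\begin{itemize}
\item[a.] Let $X$ be a compactum of dimension $n>3$. If $H^n(X)=0$ and $H^{n+1}(X,X\setminus\{x\})=0$ for all $x\in X$, then $X$ embeds in $\R^{2n}$.
\item[b.] For each $n\ge 2$ there is an $n$-dimensional ANR that does not embed in $\R^{2n}$, although it is an inverse limit of $n$-dimensional polyhedra that do.
\end{itemize}
\end{Thm}

They also found an $n$-dimensional AR that has no embedding in $\R^{2n}$ of a special kind, which they call movable. Neither example decides \ref{BorsukProblem}.

We show that the answer to \ref{BorsukProblem} is negative for every $n\ge 2$, so the bound $2n+1$ is sharp for ARs (Theorem \ref{MainTheorem}). Our example $X$ is the one-point compactification of a locally finite polyhedron. It has no locally injective map to any $2n$-manifold. Moreover, $X\times\R^k$ does not embed in $\R^{2n+k}$ for any $k$, and all finite powers of $X$ are counterexamples as well. On the positive side, we do not know the answer to the following question.

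\begin{Problem}
Does Part a) of \ref{MSThm} hold for ARs of dimension $2$ and $3$?
\end{Problem}

Our method has a parallel in the solution by Dydak and Levin \cite{DL} of the extension problem for $\rp^2$. Their task is to compress a map to $\rp^{m+1}$ into $\rp^m$. They measure the obstruction by a degree, which cannot vanish because of the Borsuk--Ulam Theorem. They then neutralize it by a surgery in which cells are attached with degree two along a family of circles. Where one surgery is not enough, they perform a second.

An embedding $X\to\R^{2n}$ also gives such a compression: it pushes the classifying map of the space of unordered pairs of distinct points of $X$ into $\rp^{2n-1}$. Our argument has similar ingredients, but applies a surgery to the domain instead of the target, in order to make the compression impossible. We start with a cone in which finitely many pairs of $n$-balls meet only at the apex. In an embedding each pair has an intersection number, and by the Borsuk--Ulam Theorem one of these numbers is not zero. Along the concentric spheres of one ball in each pair we attach mapping cylinders of degree two. The intersection number $d$ of that pair must then fit into a system
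$$x_j=2x_{j+1}+\eps_j d,\qquad j=0,1,2,\ldots,$$
with integers $x_j$, where the digits $\eps_j\in\{0,1\}$ are ours to choose. Finitely many of these equations say nothing about $d$. If the digits are not eventually periodic, the whole system forces $d=0$.

Three ingredients have earlier sources. The statement about the cone (Proposition \ref{ConeProp}) is a form of the intrinsic linking theorem of Conway--Gordon \cite{CG} and Sachs \cite{Sa}. Higher-dimensional versions are in \cite{LS} and \cite{Ta}, and \cite{LS} also relies on the Borsuk--Ulam Theorem. Compactified mapping telescopes, with the infinite divisibility they create in local homology, were applied to embedding questions in \cite{MS} and \cite{MZ}. The abelian group presented by the system above is a rank two group of the kind discovered by Pontryagin \cite{Po}. The proofs below use only textbook results.

\section{Preliminary results}

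Here we set up the obstruction and the surgery, which are combined in Section \ref{MainResults}. An integer $n\ge2$ is fixed throughout. Maps are continuous, and homology is singular with integer coefficients.

For a space $U$ and $k\ge 0$ put
$$D_k(U)=(U\times U\times\R^k)\setminus\{(u,u,0): u\in U\}.$$
It carries the free involution $(u,v,e)\mapsto(v,u,-e)$. Spheres carry the antipodal involution, and a map is {\it odd} if it commutes with the involutions. The space $D_0(U)$ is the usual deleted product, and only the case $k=0$ is needed for \ref{BorsukProblem}.

\begin{Lem}\label{GaussLem}
Suppose $h\colon U\times\R^k\to\R^m$ satisfies $h(u,e)\ne h(v,-e)$ for all $(u,v,e)\in D_k(U)$, as is the case if $h$ is injective. Then there is an odd map $D_k(U)\to S^{m-1}$.
\end{Lem}
\begin{pf}
Divide the vector $h(u,e)-h(v,-e)$ by its length.
\end{pf}

Let $W=\{1,\ldots,2n+2\}$. A {\it half} is a subset $\sigma\subset W$ with $n+1$ elements, and $\sigma'=W\setminus\sigma$ is the complementary half. Let $\mathcal H$ be the set of halves containing $1$. It has exactly one member in each complementary pair. Put
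\begin{align*}
P&=\{y\in[0,\infty)^W: y \text{ has at most $n$ non-zero coordinates}\},\\
L&=\{y\in P: |y|=1\},\quad\text{where } |y|=\textstyle\sum_i y_i.
\end{align*}
Thus $L$ is the $(n-1)$-skeleton of a $(2n+1)$-simplex and $P$ is the infinite cone over $L$. For $n=2$, $L$ is the complete graph on six vertices.

For a half $\sigma$, let $P_\sigma$ consist of those $y\in P$ that vanish outside $\sigma$, and let $L_\sigma=L\cap P_\sigma$. Since $L_\sigma$ is the boundary of an $n$-simplex, the pair $(P_\sigma,0)$ is homeomorphic to $(\R^n,0)$. As $P_\sigma\cap P_{\sigma'}=\{0\}$, the set
$$Q_\sigma=(P_\sigma\times P_{\sigma'}\times\R^k)\setminus\{(0,0,0)\}\cong\R^{2n+k}\setminus\{0\}$$
is contained in $D_k(P)$.

\begin{Prop}\label{ConeProp}
If $G\colon D_k(P)\to S^{2n+k-1}$ is odd, then there is $\sigma\in\mathcal H$ such that $G\vert Q_\sigma$ is not null-homotopic.
\end{Prop}
\begin{pf}
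Assume that all these restrictions are null-homotopic. Take the subsets $Z$ and $B_\sigma$ of $S^{2n+k}$ and the odd map $\rho\colon Z\to D_k(P)$ provided by \ref{SphereLem}, and put $g=G\circ\rho$.

Let $\sigma\in\mathcal H$. The restriction of $g$ to $Z\cap B_\sigma$ factors through $G\vert Q_\sigma$, so it is null-homotopic. By Borsuk's homotopy extension theorem it extends to $g_\sigma\colon B_\sigma\to S^{2n+k-1}$. On $B_{\sigma'}=-B_\sigma$ define $g_{\sigma'}(p)=-g_\sigma(-p)$. Since $g$ is odd, $g_{\sigma'}$ agrees with $g$ on $Z\cap B_{\sigma'}$.

We now have a map on each member of a finite closed cover of $S^{2n+k}$. Two distinct members meet only in $Z$, where both maps equal $g$. The maps therefore combine to an odd map $S^{2n+k}\to S^{2n+k-1}$. By the Borsuk--Ulam Theorem there is no such map.
\end{pf}

Given a compact polyhedron $K$ and piecewise linear (PL) maps $f_j\colon K\to K$, $j\ge0$, the {\it telescope} $T(K)$ is obtained from the disjoint union of the cylinders $K\times[j,j+1]$ by identifying $(x,j+1)$ in the $j$-th cylinder with $(f_j(x),j+1)$ in the next one. We write $T^+(K)=T(K)\cup\{\omega\}$ for its one-point compactification. The second coordinate defines a map $\ell\colon T^+(K)\to[0,\infty]$ with $\ell(\omega)=\infty$. The properties of $T^+(K)$ that we need are listed in \ref{TelescopeLem}.

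Let $\eps=(\eps_0,\eps_1,\ldots)$ be a sequence of zeros and ones. We call it {\it aperiodic} if it is not eventually periodic. For example, one can take $\eps_j=1$ exactly when $j$ is a square. Recall that $\eps$ is aperiodic if and only if the $2$-adic integer
$$\alpha(\eps)=\sum_{j\ge 0}\eps_j2^j$$
is not a rational number.

\begin{Def}[Surgery on a ball]\label{BallDef}
Let $S\vee A$ be the wedge of two oriented PL spheres of dimension $n-1$. Since $n-1\ge1$, there are PL maps $g_0,g_1\colon S\vee A\to S\vee A$ that are the identity on $S$ and satisfy
$$(g_i)_*[A]=2[A]+i[S]\quad\text{in } H_{n-1}(S\vee A).$$
Define $Y_\eps=T^+(S\vee A)$, using the maps $f_j=g_{\eps_j}$. This space contains the $n$-ball $T^+(S)$, which is the cone over $S$ with apex $\omega$. We denote the corresponding open ball $(S\times(0,\infty))\cup\{\omega\}$ by $O$.
\end{Def}

For $n=2$ one can let $g_0$ send the loop $A$ to $AA$ and let $g_1$ send it to $AAS$. A digit $0$ then contributes a M\"obius band, and a digit $1$ contributes a cell that also runs once around a circle of the disk $T^+(S)$.

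By \ref{TelescopeLem}, the group $V_\eps=H_n(Y_\eps,Y_\eps\setminus\{\omega\})$ is the direct limit of copies of $H_{n-1}(S\vee A)$ under the maps $(g_{\eps_j})_*$. The class $[S]$ gives the same element $c\in V_\eps$ at every level. The class $[A]$ at level $j$ gives an element $a_j\in V_\eps$, and
\begin{equation}\label{Relations}
a_j=2a_{j+1}+\eps_jc\qquad(j\ge0).
\end{equation}
Note that $c$ is the image of the generator $\mu$ of $H_n(O,O\setminus\{\omega\})\cong\Z$ whose boundary is $[S\times\{1\}]$.

\begin{Lem}\label{HomLem}
Every homomorphism $\phi\colon V_\eps\to\Z$ satisfies $\phi(a_0)=\alpha(\eps)\phi(c)$ in the ring of $2$-adic integers. In particular, $\phi(c)=0$ if $\eps$ is aperiodic.
\end{Lem}
\begin{pf}
By \eqref{Relations} and induction,
$$\phi(a_0)=2^j\phi(a_j)+\phi(c)\sum_{i<j}\eps_i2^i$$
for all $j$. Each $\phi(a_j)$ is an integer, so $2^j\phi(a_j)$ tends to $0$ in the $2$-adic topology. This gives the formula. If $\phi(c)\ne0$, then $\alpha(\eps)=\phi(a_0)/\phi(c)$ is rational.
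\end{pf}

Let $N\ge1$. The space $(O\times\R^N)\setminus\{(\omega,0)\}$ is homeomorphic to $\R^{n+N}\setminus\{0\}$. By the {\it degree} of a map
$$G\colon (Y_\eps\times\R^N)\setminus\{(\omega,0)\}\to S^{n+N-1}$$
we mean the degree of its restriction to that subspace.

\begin{Lem}\label{DegreeLem}
The degree of any such $G$ equals $\phi(c)$ for some homomorphism $\phi\colon V_\eps\to\Z$. If $\eps$ is aperiodic, then $G$ is null-homotopic on $(O\times\R^N)\setminus\{(\omega,0)\}$.
\end{Lem}
\begin{pf}
Let $E$ be the domain of $G$. It is the union of the open sets $(Y_\eps\setminus\{\omega\})\times\R^N$ and $Y_\eps\times(\R^N\setminus\{0\})$. Hence the cross product with a generator $\nu$ of $H_N(\R^N,\R^N\setminus\{0\})$ is defined on $V_\eps$. Let $\phi$ be the composition
$$V_\eps\xrightarrow{\ \times\nu\ }H_{n+N}(Y_\eps\times\R^N,E)\xrightarrow{\ \partial\ }H_{n+N-1}(E)\xrightarrow{\ G_*\ }\Z,$$
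where $H_{n+N-1}(S^{n+N-1})$ is identified with $\Z$.

The class $\partial(\mu\times\nu)$ generates $H_{n+N-1}((O\times\R^N)\setminus\{(\omega,0)\})$. By naturality its image in $H_{n+N-1}(E)$ is $\partial(c\times\nu)$. So, for the appropriate sign of $\nu$, the degree of $G$ is $\phi(c)$. If $\eps$ is aperiodic, the degree is $0$ by \ref{HomLem}, and Hopf's theorem gives the null-homotopy.
\end{pf}

We now apply this surgery to one ball in each complementary pair of the cone over $L$.

\begin{Def}[The space $X_\eps$]\label{SpaceDef}
Let $v$ be the vertex of $L$ corresponding to $1\in W$. For each $\sigma\in\mathcal H$ attach a new $(n-1)$-sphere $A_\sigma$ to $L$ at $v$, and put
$$K=L\vee\bigvee_{\sigma\in\mathcal H}A_\sigma.$$
Since $v\in L_\sigma$, we can identify $L_\sigma\vee A_\sigma$ with the wedge $S\vee A$ of \ref{BallDef}. Let $f_j\colon K\to K$ be the identity on $L$ and $g_{\eps_j}$ on each $L_\sigma\vee A_\sigma$. These prescriptions are compatible, because the subspaces involved overlap only in $L$, where each of the maps is the identity. Define $X_\eps=T^+(K)$, using the maps $f_j$.
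\end{Def}

\section{Main results}\label{MainResults}

\begin{Thm}\label{NoOddMap}
The space $X_\eps$ is an $n$-dimensional AR, and $X_\eps\setminus\{\omega\}$ is a locally finite polyhedron. If $\eps$ is aperiodic, $U$ is a neighborhood of $\omega$, and $k\ge0$, then there is no odd map $D_k(U)\to S^{2n+k-1}$.
\end{Thm}
\begin{pf}
The first sentence follows from \ref{TelescopeLem}, as $\dim K=n-1$.

Suppose $G\colon D_k(U)\to S^{2n+k-1}$ is odd. For some $j$ the set $U$ contains $\ell^{-1}[j,\infty]$. That set is the space of \ref{SpaceDef} for the sequence $(\eps_j,\eps_{j+1},\ldots)$, which is again aperiodic. So we may assume $U=X_\eps$.

All the $f_j$ are the identity on $L$, so $T(L)=L\times[0,\infty)$. Embed $P$ in $T^+(L)\subset X_\eps$ by sending $0$ to $\omega$ and $y\ne0$ to $(y/|y|,1/|y|)$. Then $G$ restricts to an odd map on $D_k(P)$.

Fix $\sigma\in\mathcal H$. The subspace $Y=T^+(L_\sigma\vee A_\sigma)$ is a copy of $Y_\eps$, and its open ball $O$ is $P_\sigma$. The polyhedra $L_\sigma\vee A_\sigma$ and $L_{\sigma'}$ are disjoint and invariant under all the $f_j$. Hence $Y\cap P_{\sigma'}=\{\omega\}$ by Part c) of \ref{TelescopeLem}, and so
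$$(Y\times P_{\sigma'}\times\R^k)\setminus\{(\omega,\omega,0)\}\subset D_k(X_\eps).$$
Identify $P_{\sigma'}\times\R^k$ with $\R^N$, $N=n+k$, so that $(\omega,0)$ is the origin. The target of $G$ is $S^{n+N-1}$, so \ref{DegreeLem} applies to the restriction of $G$ to the set displayed above. It says that $G\vert Q_\sigma$ is null-homotopic.

This holds for every $\sigma\in\mathcal H$, which contradicts \ref{ConeProp}.
\end{pf}

\begin{Cor}\label{ManifoldCor}
If $\eps$ is aperiodic and $k\ge0$, then there is no locally injective map from $X_\eps\times\R^k$ to a topological manifold of dimension $2n+k$.
\end{Cor}
\begin{pf}
Such a map would send a product $U\times B$ injectively into a chart, where $U$ is a neighborhood of $\omega$ and $B\cong\R^k$ is an open ball. By \ref{GaussLem} there would be an odd map $D_k(U)\to S^{2n+k-1}$, contrary to \ref{NoOddMap}.
\end{pf}

\begin{Cor}\label{PowerCor}
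If $\eps$ is aperiodic and $r\ge1$, then $X_\eps^r$ is an AR of dimension $nr$ that does not embed in $\R^{2nr}$.
\end{Cor}
\begin{pf}
A finite product of ARs is an AR. The dimension of $X_\eps^r$ is at most $nr$ by the product inequality, and $X_\eps^r$ contains a ball of that dimension.

Suppose $F\colon X_\eps^r\to\R^{2nr}$ is an embedding. Let $\lambda\colon\R^{2n}\to P\subset X_\eps$ be the map of \ref{MedianLem} and put $k=2n(r-1)$. Define $h\colon X_\eps\times\R^k\to\R^{2n+k}$ by
$$h(u,e_2,\ldots,e_r)=F(u,\lambda(e_2),\ldots,\lambda(e_r)),\qquad e_i\in\R^{2n}.$$
If $h(u,e)=h(v,-e)$, then $u=v$ and $\lambda(e_i)=\lambda(-e_i)$ for all $i$, so $e=0$. Now \ref{GaussLem} contradicts \ref{NoOddMap}.
\end{pf}

\begin{Thm}\label{MainTheorem}
For $n\ge2$ the following conditions are equivalent:
\begin{itemize}
\item[1.] Every $n$-dimensional compact AR embeds in $\R^m$.
\item[2.] $m\ge 2n+1$.
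\end{itemize}
\end{Thm}
\begin{pf}
2)$\implies$1) is part of \ref{MN}.

1)$\implies$2). Let $\eps$ be aperiodic. By \ref{NoOddMap}, $X_\eps$ is an $n$-dimensional AR. By \ref{ManifoldCor} with $k=0$, it does not embed in $\R^{2n}$.
\end{pf}

\section{The degrees that survive the surgery}

We can say exactly what the surgery does for an arbitrary sequence of digits. The answer explains why the construction needs infinitely many steps that do not repeat.

\begin{Thm}\label{DegreeThm}
Let $\eps$ be any sequence of zeros and ones, let $N\ge1$, and let $d\in\Z$. The following conditions are equivalent:
\begin{itemize}
\item[a.] Some map $(Y_\eps\times\R^N)\setminus\{(\omega,0)\}\to S^{n+N-1}$ has degree $d$.
\item[b.] The $2$-adic integer $d\cdot\alpha(\eps)$ belongs to $\Z$.
\end{itemize}
\end{Thm}
\begin{pf}
a)$\implies$b) follows from \ref{DegreeLem} and \ref{HomLem}.

b)$\implies$a). The numbers
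$$x_j=2^{-j}\Big(d\cdot\alpha(\eps)-d\sum_{i<j}\eps_i2^i\Big)$$
belong to $\Z$ and satisfy $x_j=2x_{j+1}+\eps_jd$. Choose maps $q_j\colon S\vee A\to S^{n-1}$ of degree $d$ on $S$ and of degree $x_j$ on $A$. By Hopf's theorem $q_j$ is homotopic to $q_{j+1}\circ g_{\eps_j}$. These homotopies define a map $q\colon T(S\vee A)\to S^{n-1}$.

Define $h\colon Y_\eps\to\R^n$ by $h(\omega)=0$ and $h(p)=q(p)/(1+\ell(p))$ for $p\ne\omega$. Then $h$ is continuous, $h^{-1}(0)=\{\omega\}$, and $h_*\mu$ is $d$ times a generator of $H_n(\R^n,\R^n\setminus\{0\})$. So the map $(p,e)\mapsto(h(p),e)/\|(h(p),e)\|$ has degree $\pm d$. Compose it with a reflection if necessary.
\end{pf}

If $\eps$ is eventually periodic, then $\alpha(\eps)$ is a fraction with odd denominator, and that denominator occurs as a degree. Aperiodicity is therefore necessary in \ref{DegreeLem}.

The same algebra shows which hypothesis of \ref{MSThm} fails for our examples.

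\begin{Prop}
If $\eps$ is aperiodic, then $H^{n+1}(X_\eps,X_\eps\setminus\{\omega\})\ne0$.
\end{Prop}
\begin{pf}
By \ref{TelescopeLem}, the group $V=H_n(X_\eps,X_\eps\setminus\{\omega\})$ is a direct limit of copies of $H_{n-1}(K)$, so it is countable. Fix $\sigma\in\mathcal H$. The class $[L_\sigma]$ is non-zero at every level, so it is non-zero in $V$. It is the image of $c\in V_\eps$, so by \ref{HomLem} every homomorphism $V\to\Z$ annihilates it. Thus $V$ is not free. By Stein's theorem, a countable abelian group $V$ with $\mathrm{Ext}(V,\Z)=0$ is free. Hence $\mathrm{Ext}(V,\Z)\ne0$, and the universal coefficient theorem finishes the proof.
\end{pf}

\section{Appendix A}

This appendix records the standard facts about compactified telescopes that were used above.

\begin{Lem}\label{TelescopeLem}
Let $K$ be a compact polyhedron of dimension $n-1$ and let $f_j\colon K\to K$, $j\ge0$, be PL maps.
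\begin{itemize}
\item[a.] $T(K)$ is a locally finite polyhedron, and $T^+(K)$ is an AR of dimension $n$.
\item[b.] The boundary homomorphism identifies $H_n(T^+(K),T(K))$ with $H_{n-1}(T(K))$, which is the direct limit of copies of $H_{n-1}(K)$ under the maps $(f_j)_*$.
\item[c.] If $B$ is a compact subpolyhedron of $K$ with $f_j(B)\subset B$ for all $j$, then $T^+(B)$ is a closed subspace of $T^+(K)$. If $B$ and $B'$ are two disjoint such subpolyhedra, then $T^+(B)\cap T^+(B')=\{\omega\}$.
\end{itemize}
\end{Lem}
\begin{pf}
a). The mapping cylinder of a PL map of compact polyhedra is a compact polyhedron containing both ends as subpolyhedra. Hence $T(K)$ is a countable, locally finite polyhedron of dimension $n$. So $T^+(K)$ is a compactum, and it has dimension $n$ by the countable sum theorem. The sets $\ell^{-1}[j,\infty]$ form a base of neighborhoods of $\omega$.

For $t\ge0$ let $\Phi_t\colon T(K)\to T(K)$ slide points forward by $t$. Explicitly, if $(x,s)$ lies in the $j$-th cylinder and $s+t\in[i,i+1]$ with $i\ge j$, then $\Phi_t(x,s)$ is the point
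$$(f_{i-1}\circ\cdots\circ f_j(x),\,s+t)$$
of the $i$-th cylinder. This respects the identifications and is continuous in the point and $t$ jointly. Put $\Phi_t(p)=\omega$ if $p=\omega$ or $t=\infty$. Then $\ell(\Phi_t(p))=\ell(p)+t$ for all $p$ and $t$, and this shows that
$$\Phi\colon T^+(K)\times[0,\infty]\to T^+(K)$$
is continuous at the added points as well.

The homotopy $\Phi$ contracts each set $\ell^{-1}[j,\infty]$ to $\omega$ within itself. So $T^+(K)$ is contractible, and it is locally contractible at $\omega$. At all other points it is locally a polyhedron. A contractible, locally contractible compactum of finite dimension is an AR \cite[Chapter V]{Bo}.

b). The first statement follows from the exact sequence of the pair, since $T^+(K)$ is contractible and $n\ge2$. Every compact subset of $T(K)$ lies in some $\ell^{-1}[0,j]$, and that set deformation retracts to $\ell^{-1}(j)=K$. Under these retractions the inclusion of $\ell^{-1}[0,j]$ in $\ell^{-1}[0,j+1]$ corresponds to $f_j$. This gives the second statement.

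c). Each point of $T(K)$ has a unique representative $(x,s)$ in one of the half-open cylinders $K\times[j,j+1)$. So the natural map $T^+(B)\to T^+(K)$ is injective, and its image consists of $\omega$ and the points with $x\in B$. It is continuous, at $\omega$ because it preserves $\ell$. By compactness it is a closed embedding, and both statements follow.
\end{pf}

\section{Appendix B}

The two lemmas below concern only the cone $P$. Both are proved by sorting the coordinates of a vector and cutting the list in the middle.

\begin{Lem}\label{SphereLem}
Let $k\ge0$. There are a closed set $Z=-Z$ in $S^{2n+k}$, an odd map $\rho\colon Z\to D_k(P)$, and closed sets $B_\sigma\subset S^{2n+k}$ indexed by all halves $\sigma$, with the following properties:
\begin{itemize}
\item[a.] The sets $B_\sigma$ cover $S^{2n+k}$, and $B_{\sigma'}=-B_\sigma$.
\item[b.] $B_\sigma\cap B_\tau\subset Z$ whenever $\sigma\ne\tau$.
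\item[c.] $\rho(Z\cap B_\sigma)\subset Q_\sigma$.
\end{itemize}
\end{Lem}
\begin{pf}
Regard $S^{2n+k}$ as the unit sphere of the vector space
$$\{(x,e)\in\R^W\times\R^k:\textstyle\sum_i x_i=0\},$$
which has dimension $2n+1+k$. List the $2n+2$ coordinates of $x$ in non-decreasing order, and let $a(x)\le b(x)$ be the entries in positions $n+1$ and $n+2$. The functions $a$ and $b$ are continuous, and $a(-x)=-b(x)$. Define $y(x),z(x)\in[0,\infty)^W$ by
$$y(x)_i=\max\{x_i-b(x),0\},\qquad z(x)_i=\max\{a(x)-x_i,0\}.$$
At most $n$ coordinates of $x$ exceed $b(x)$, and at most $n$ are smaller than $a(x)$. So $y(x)$ and $z(x)$ lie in $P$. Their supports are disjoint, and $y(-x)=z(x)$. Put
$$Z=\{(x,e)\in S^{2n+k}: a(x)=b(x)\},\qquad \rho(x,e)=(y(x),z(x),e).$$

Suppose $(x,e)\in Z$ and $y(x)=z(x)$. Having disjoint supports, both vectors are zero. Then all coordinates of $x$ equal $a(x)=b(x)$, so $x=0$ and therefore $e\ne0$. Hence $\rho$ takes values in $D_k(P)$. It is odd because $y(-x)=z(x)$.

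Finally put
$$B_\sigma=\{(x,e)\in S^{2n+k}: x_i\ge x_j\text{ for all } i\in\sigma,\ j\in\sigma'\}.$$
Part a) is clear. On $B_\sigma$ we have $b(x)=\min_{i\in\sigma}x_i$ and $a(x)=\max_{j\in\sigma'}x_j$. If $(x,e)\in B_\sigma\setminus Z$, it follows that $\sigma=\{i: x_i\ge b(x)\}$. So $\sigma$ is determined by the point, which proves b). It also follows that on $B_\sigma$ the vector $y(x)$ vanishes outside $\sigma$ and $z(x)$ vanishes outside $\sigma'$. Since $\rho$ omits $(0,0,0)$, this proves c).
\end{pf}

\begin{Lem}\label{MedianLem}
There is a map $\lambda\colon\R^{2n}\to P$ such that $\lambda(x)\ne\lambda(-x)$ for all $x\ne0$.
\end{Lem}
\begin{pf}
Identify $\R^{2n}$ with $\{x\in\R^{2n+1}:\sum_i x_i=0\}$ and let $m(x)$ be the median of the coordinates of $x$. Put $\lambda(x)_i=\max\{x_i-m(x),0\}$ for $i\le 2n+1$, and $\lambda(x)_{2n+2}=0$. At most $n$ coordinates exceed the median, so $\lambda(x)\in P$. Since $m(-x)=-m(x)$, we have $\lambda(x)_i-\lambda(-x)_i=x_i-m(x)$ for $i\le2n+1$. If all these differences vanish, then the coordinates of $x$ are equal, and so $x=0$.
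\end{pf}

\end{document}
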